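\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\sub}[2]{\medskip\noindent{\bf #1\ #2}\ }
\newenvironment{stm}[1]{\medskip\noindent{\bf #1}\ \it}{\par}
\newenvironment{pf}[1][Proof.]{\medskip\noindent{\it #1}\ }{\hfill$\Box$\par}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\W}{\mathsf W}
\newcommand{\cZ}{\check Z}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\sym}{sym}
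\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{\bf A TQFT for the LMO invariant\\ on all three-dimensional cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which degree $n$ coefficients of the LMO invariant are partition functions of TQFTs that satisfy all of Atiyah's axioms, take values in finite-dimensional super vector spaces, and are defined on all cobordisms. The answer is an explicit integrality condition of Riemann--Roch type, which a multiple of every rational coefficient satisfies. We also determine when the signature anomaly can be removed. In degree one, $a$ times the Casson--Walker--Lescop invariant, with a suitable phase, is such a partition function exactly when $a\in12\zz$. The same construction gives a Rozansky--Witten TQFT for every compact hyperk\"ahler manifold.
\end{abstract}

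\noindent The invariant $\Omega_n$ of Le, Murakami and Ohtsuki \cite{LMO} assigns to a closed oriented 3-manifold a combination of trivalent graphs of degree at most $n$. Building on Murakami and Ohtsuki \cite{MO}, Cheptea and Le \cite{CL} extended it to an anomaly-free functor on a category of cobordisms. Their cobordisms are connected, have connected top and bottom, and satisfy a Lagrangian condition in homology. The state spaces are infinite-dimensional, only a subgroup of the mapping class group acts, and two of Atiyah's axioms \cite{At}, multiplicativity and duality, are not imposed. The LMO functor of Cheptea, Habiro and Massuyeau \cite{CHM} and its extension by Nozaki \cite{No} also require a Lagrangian condition. Disconnected surfaces are allowed in \cite{MO}, but there the space of a disjoint union is larger than the tensor product.

We remove these restrictions. By a {\it TQFT} we mean a symmetric monoidal functor, with values in finite-dimensional complex super vector spaces, on the category of all oriented 3-cobordisms, where each connected component carries an integer signature weight. Our results are:
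\begin{itemize}
\item a necessary and sufficient condition for a degree $n$ coefficient of $\Omega_n$ to be the partition function of a TQFT; a multiple of every rational coefficient satisfies it (Theorem 0.4, part 1)
\item a necessary and sufficient condition for the existence of such a TQFT without anomaly (Theorem 0.4, part 2)
\item a proof that matrix elements of these TQFTs recover the diagram-valued invariants of manifolds with boundary (Proposition 3.8)
\item a TQFT with the state spaces predicted by Rozansky and Witten \cite{RW}, for every compact hyperk\"ahler manifold (Theorem 4.3).
\end{itemize}
Two features differ from \cite{CL}, and both are forced. The weights cannot be dropped in general. Also, the state spaces must contain odd vectors (see the remark in 3.5). So they are not spanned by vectors of 3-manifolds, which is the meaning of non-degeneracy in \cite{CL}; what we prove is that their pairings are perfect.

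We evaluate chord diagrams in a purely odd Lie algebra of rank $2n$, whose structure constants lie in a nilpotent ring. This comes from the work of Kontsevich \cite{Ko}, Kapranov \cite{Ka} and Roberts--Willerton \cite{RoW} on Rozansky--Witten weight systems. The reading of the LMO construction as integration in dimension $-2n$ is from \cite{BGRT}; see also \cite{HT}. Sawon \cite{Sa} applied hyperk\"ahler weight systems to \cite{MO} for manifolds with connected boundary, and left the disconnected case open. A programme for constructing the Rozansky--Witten TQFT is described in \cite{Ro}. The difficulty with several boundary components is common to non-semisimple theories, which are usually defined only on connected surfaces \cite{KL} or on admissible cobordisms \cite{DGGPR}. We reduce it to a numerical Riemann--Roch identity, and then enlarge the coefficient ring until that identity holds. For the analogous relation between Riemann--Roch and the Cardy condition in dimension two, see \cite{CW}.

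Section 1 describes the cobordism category and the effect of gluing on surgery presentations. Section 2 introduces the coefficient rings and proves the identity needed for self-gluing. Section 3 constructs the TQFT and proves the main theorem. Section 4 treats degrees one and two, and hyperk\"ahler manifolds.

\sub{0.1}{Chord diagrams.}
We use the terminology of \cite{CL} and work over $\cc$. Chord diagrams are taken modulo AS, IHX and STU. The space $\A_n(\emptyset)$ is spanned by trivalent graphs with $2n$ vertices, and $\theta$ is the theta graph. The map $\sym$ attaches the legs of an open diagram to intervals, averaging over all orders; it is an isomorphism. The map $\cl$ sums over all ways of joining the legs in pairs, and $\omega_{2j}$ is the wheel with $2j$ legs.

Let $Z$ be the Kontsevich integral of framed q-tangles, defined with an even horizontal associator \cite{LM}. By \cite{BLT} its value on the unknot is $\nu=\sym\Upsilon$, where
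\[
\Upsilon=\exp\sum_{j\ge1}b_{2j}\omega_{2j},\qquad \sum_{j\ge 1}b_{2j}x^{2j}=\frac12\log\frac{\sinh(x/2)}{x/2}.
\]
We obtain $\cZ$ from $Z$ by adding one more $\nu$ to each closed component. The map $\iota_n$ removes the circles of the skeleton. On each circle it symmetrizes the legs, keeps the terms with exactly $2n$ legs and joins these in pairs in all ways. Each resulting loop without vertices is replaced by $-2n$.

\sub{0.2}{The LMO invariant.}
Fix $n\ge1$. Let $O^p$ be the $p$-framed unknot and $u_\pm=\iota_n\cZ(O^{\pm1})$. If the linking matrix of a framed link $L$ has $\sigma_+$ positive and $\sigma_-$ negative eigenvalues, then $\Omega_n(S^3_L)$ is the part of degree $\le n$ of $u_+^{-\sigma_+}u_-^{-\sigma_-}\iota_n\cZ(L)$. We need three known facts.
\begin{itemize}
\item[(L1)] In degrees $\le n$ we have $u_\pm=(\mp1)^n\gamma\, e^{\mp\theta/16}$, where $\gamma\in\A(\emptyset)$ has constant term $1$ and does not depend on the sign \cite{BL,BGRT}.
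\item[(L2)] $\Omega_n$ is multiplicative under connected sum. If $b_1(M)>0$, then $\Omega_n(M)$ is concentrated in degree $n$ \cite{LMO}.
\item[(L3)] The values of $\Omega_n$ on integral homology spheres span $\A_{\le n}(\emptyset)$ (\cite{Le}; see \cite[Lemma 3.4]{CL}).
\end{itemize}
Let $\varphi$ be a linear form on $\A_n(\emptyset)$, extended by zero to the other degrees. Put $\zeta=1$ if $n$ is even and $\zeta=\sqrt{-1}$ if $n$ is odd. For a closed connected oriented 3-manifold $M$ and a weight $s\in\zz$, set
\begin{equation}\label{Iphi}
I_\varphi(M,s)=\zeta^{\,s+1-b_1(M)}\,\varphi\big(e^{-s\theta/16}\,\Omega_n(M)\big).
\end{equation}
Thus $I_\varphi(M,0)$ is $\varphi(\Omega_n(M))$ when $n$ is even, and differs from it by a phase when $n$ is odd.

\sub{0.3}{Riemann--Roch numbers.}
Let $\pm x_1,\dots,\pm x_n$ be the weights of the standard representation of $\Sp(2n,\cc)$, and let $p_{2j}=\sum_i x_i^{2j}$. Define a linear form $\langle\ \rangle_\varphi$ on symmetric power series in $x_1^2,\dots,x_n^2$. It vanishes outside degree $2n$, and
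\[
\langle p_{2j_1}\cdots p_{2j_r}\rangle_\varphi=(-\tfrac12)^r\,\varphi\big(\cl(\omega_{2j_1}\cdots\omega_{2j_r})\big)\qquad(j_1+\dots+j_r=n).
\]
For a representation $A$ of $\Sp(2n,\cc)$ with character $\ch A$, put
\[
\chi_\varphi(A)=\langle\Td\cdot\ch A\rangle_\varphi,\qquad \Td=\prod_{i=1}^n\Big(\frac{x_i/2}{\sinh(x_i/2)}\Big)^2 .
\]
We call $\varphi$ {\it integral} if $\chi_\varphi(A)\in\zz$ for every $A$.

The representation ring is $\zz[y_1,\dots,y_n]^{S_n}$, where $y_i=e^{x_i}-2+e^{-x_i}=x_i^2+\cdots$. The form $\chi_\varphi$ vanishes on homogeneous polynomials of degree $>n$ in the $y_i$. So integrality is a finite set of conditions, and every $\varphi$ with rational values on graphs has a positive integer multiple that is integral.

\begin{stm}{0.4 Theorem.}
Let $n\ge1$ and let $\varphi$ be a nonzero linear form on $\A_n(\emptyset)$.

1) There is a TQFT whose value on every closed connected $(M,s)$ is $I_\varphi(M,s)$ if and only if $\varphi$ is integral.

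2) There is an anomaly-free TQFT whose value on every closed connected $M$ is $\varphi(\Omega_n(M))$ if and only if $\varphi$ is integral, $n$ is even, and $\varphi$ vanishes on $\theta\cdot\A_{n-1}(\emptyset)$.
\end{stm}

\section{The topological category}

\sub{1.1}{Definitions.}
Let $\Gamma_g\subset\rr^3$ be the planar ribbon graph made of a rectangle, the {\it coupon}, with $g$ bands attached side by side to its lower edge. Let $N_g$ be a regular neighbourhood of it and $\Sigma_g=\partial N_g$. We take these symmetric under the left-right reflection $\rho$.

A {\it bordered manifold} is a compact oriented 3-manifold in which each boundary component is identified with some $-\Sigma_g$. Gluing in the handlebodies $N_g$ gives a closed manifold, the {\it filling}. Any two boundary components of the same genus can be glued to each other by $\rho$.

A {\it weight} is an integer attached to each connected component. It stands for the signature of a connected oriented 4-manifold bounded by the filling of that component. When two boundary components are glued, we glue the 4-manifolds along the two copies of $N_g$, and the signature of the result is the new weight. By Novikov additivity the change of weight does not depend on the 4-manifolds chosen. This is Walker's description of the signature extension \cite{Wa,Tu}, taken component by component as in \cite{BDSV}.

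The objects of our category $\mathfrak C$ are finite sequences of genera. A morphism is a diffeomorphism class of weighted bordered manifolds whose boundary components are divided into an ordered bottom and an ordered top. Composition is gluing, and the monoidal product is disjoint union. The identity of $\Sigma_g$ is the cylinder $C_g$ with weight $0$; its 4-manifold is $N_g\times[0,1]$. Forgetting weights gives a category equivalent to that of all oriented 3-cobordisms. A TQFT is a symmetric monoidal functor from $\mathfrak C$ to finite-dimensional super vector spaces. It is {\it anomaly-free} if it does not depend on the weights.

\sub{1.2}{Surgery presentations.}
A {\it presentation} of genera $(g_1,\dots,g_k)$ is a framed oriented tangle $T$ in the lower half-space whose endpoints lie on a line, in $k$ consecutive groups. The $i$-th group has $2g_i$ points, joined in consecutive pairs by $g_i$ arcs running from the left point to the right one. The closed components form a link $L$, with $|L|$ components and signature $\sigma(L)$.

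Placing a coupon on each group gives embedded copies of $\Gamma_{g_1},\dots,\Gamma_{g_k}$. We call the parallel strands just below a coupon a {\it bundle}. Surgery on $L$ and removal of neighbourhoods of the graphs gives a connected bordered manifold. Its filling bounds the 4-manifold $X_L$ obtained by attaching 2-handles to $B^4$ along $L$, and $X_L$ has signature $\sigma(L)$.

Every connected bordered manifold has a presentation. By Kirby's theorem for manifolds containing graphs (\cite[II.3]{Tu}, \cite[Proposition 2.1]{MO}), two presentations of the same manifold are related by:
\begin{itemize}
\item[(M1)] isotopy of the union of $L$ and the ribbon graphs;
\item[(M2)] reversal of a component of $L$;
\item[(M3)] insertion or deletion of a split $O^{\pm1}$;
\item[(M4)] a slide of an arc, or of a component of $L$, over another component of $L$.
\end{itemize}
Move (M1) is generated by isotopies of $T$ fixing the endpoints and three moves performed just below the coupons:
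\begin{itemize}
\item[(a)] two neighbouring bundles cross, exchanging their coupons;
\item[(b)] a bundle receives a full twist;
\item[(c)] a crossing between a whole bundle and another strand is changed.
\end{itemize}
Indeed, (a) and (b) generate the fundamental group of the space of configurations of framed points in $\rr^3$. A generic isotopy fixing the coupons can be pushed into the lower half-space, except when a strand crosses the vertical ray above a coupon, and that is move (c).

\begin{stm}{1.3 Proposition.}
1) Let $T_1,T_2$ present $(M_1,s_1)$, $(M_2,s_2)$, and let the last group of $T_1$ and the first group of $T_2$ have genus $g$. Place $T_1,T_2$ side by side and join these groups by $2g$ nested caps. The result $T'$ presents the glued manifold $(M',s')$, and
\[
s'-\sigma(L')=s_1-\sigma(L_1)+s_2-\sigma(L_2).
\]

2) Let $T$ present $(M,s)$, and let its first two groups have genus $g$. Encircle the first bundle by a $0$-framed unknot, and join the two groups by $2g$ nested caps. The result $T'$ presents the glued manifold $(M',s')$, and $s'-\sigma(L')=s-\sigma(L)$.
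\end{stm}

\begin{pf}
Since the change of weight is independent of the 4-manifolds, we may use the manifolds $X_L$. Gluing two copies of $N_g$ amounts to attaching $N_g\times[0,1]$. This consists of a 1-handle with its feet at the two coupons, and $g$ 2-handles. Each 2-handle is attached along an arc of the first group joined, through the 1-handle, to the mirror arc of the second.

In case 1 the 1-handle merges two 4-balls, and we obtain $X_{L'}$. In case 2, draw the 1-handle as a dotted circle around the $2g$ strands that pass through it. Replacing the dot by the framing $0$ is a surgery on a circle in the interior. It gives $X_{L'}$ and changes neither the boundary nor the signature. The other graphs are not affected.
\end{pf}

\sub{1.4}{Cylinders.}
The manifold $N_g\times[0,1]$ is $B^4$ with $g$ 1-handles, and each loop of either core graph runs once through the corresponding handle. So $C_g$ has a presentation $T_g$ in which $L$ is a $0$-framed unlink with components $z_1,\dots,z_g$. If $a_j$ are the arcs of the first group and $a_j'$ their mirror arcs, then $z_j$ links $a_j$ and $a'_j$ once each, and all other linking numbers vanish.

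Let $h$ be an orientation-preserving diffeomorphism of $N_g$. Its action $h_*$ on $H_1(N_g)$ can be any element of $GL_g(\zz)$. Let $C_h$ be the cylinder of weight $0$ whose bottom parametrization is changed by $h$. These cylinders compose as the diffeomorphisms do, with no change of weight, because copies of $N_g\times[0,1]$ glue to $N_g\times[0,1]$. After an isotopy $h$ fixes the coupon. Replacing the first graph of $T_g$ by its image under $h$ then gives a presentation $T_h$ of $C_h$. In $T_h$ the linking numbers of the $z_j$ with the first group form the matrix $h_*$. The arcs of the first group may link one another, and the remaining linking numbers are unchanged.

\section{The algebraic-combinatorial category}

All tensor products and compositions follow the Koszul sign rule. Let $V$ be a complex symplectic space of dimension $2n$, and $G\subset\Sp(V)$ a reductive subgroup. Except in 4.3 the reader may take $G=\Sp(V)$. Let $\g$ be $V$ placed in odd parity. The symplectic form is a supersymmetric metric on $\g$, and $\sdim\g=-2n$.

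\sub{2.1}{Coefficient algebras.}
A {\it coefficient algebra} is a graded supercommutative algebra $R=\bigoplus_{q\ge0}R^q$ with $R^0=\cc$, on which $G$ acts rationally by graded automorphisms, together with an even invariant element
\[
c=\sum c_a^j\,\xi^a\otimes X_j\in R^1\otimes\g^*\otimes\Lie G .
\]
Here $\xi^a$ and $X_j$ are bases. The parity in $R$ need not be the degree modulo 2. We require:
\begin{itemize}
\item[(R1)] via $\Lie G\subset S^2V^*$, the element $c$ is a symmetric cubic form on $V$;
\item[(R2)] the derivations $\partial_a=\sum_jc_a^jX_j$ of $R$ are zero.
\end{itemize}
We call $R$ a {\it Poincar\'e algebra} if, in addition, $R^q=0$ for $q>2n$, each irreducible $G$-module has finite multiplicity in $R$, and an even invariant isomorphism $\int:R^{2n}\to\cc$ is given for which the pairing $\int rr'$ on $R$ is non-degenerate. We extend $\int$ by zero to the other degrees.

\sub{2.2}{The category $\Sc$.}
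Its objects are the finite-dimensional $G$-supermodules, with unit $\one=\cc$. Its morphisms form the super vector spaces
\[
\Hom(A,A')=(R\otimes\Hom_\cc(A,A'))^G ,
\]
which are graded by {\it $R$-degree}. If $R$ is a Poincar\'e algebra, they are finite-dimensional, and $\int f\circ x$ is a perfect pairing between $\Hom(A,\one)$ and $\Hom(\one,A)$.

The element $c$ defines even morphisms $\alpha_A:\g\otimes A\to A$, with $\alpha_\one=0$ and the Leibniz rule on tensor products. Every morphism $f$ commutes with $\alpha$. Indeed, $f$ is $G$-invariant, so its commutator with $X_j$ is minus the action of $X_j$ on its coefficients in $R$, and (R2) applies.

Taking $f=\alpha_A$ gives the STU relation, and for $A=\g$ the Jacobi identity. The bracket $\alpha_\g$ is antisymmetric by (R1). Thus $\g$ is a metric Lie algebra in $\Sc$, every object is a $\g$-module, and we have the usual weight system $\W$ (see \cite{RoW}). Each trivalent vertex, and each leg on a strand coloured by an object, contributes $1$ to the $R$-degree. In particular
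\begin{equation}\label{kill}
f\circ\alpha_A=0\qquad\text{for all }f\in\Hom(A,\one).
\end{equation}

\sub{2.3}{Uncoloured arcs and circles.}
Let $U=\bigoplus_{m=0}^{2n}S^m\g$, which is the exterior algebra of $V$. We call $m$ the {\it $U$-degree}. Applying $\sym^{-1}$ and then $\W$ assigns to a chord diagram on $k$ arcs an element of $\Hom(\one,U^{\otimes k})$. The following are standard properties of $\sym$.

Concatenation of arcs induces a product $U\otimes U\to U$ in $\Sc$. It is the product of $S\g$ plus terms given by forests, in which each trivalent vertex raises the $R$-degree by one and lowers the $U$-degree by one. Doubling an arc induces the usual coproduct $\Delta$ of $S\g$. Attaching a leg to one end of an arc, minus attaching it to the other end, induces $\alpha_U$. So a leg attached to a whole bundle, meaning the signed sum over its $2g$ strands, acts on $U^{\otimes g}$ by $\alpha$.

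Let $\mu:U\to\one$ vanish in $U$-degree $<2n$ and be the sum over all pairings on the line $S^{2n}\g$. It is a nonzero multiple of the Berezin integral. Since $U$ has nothing above degree $2n$,
\begin{equation}\label{integral}
(1\otimes\mu)\Delta(x)=(\mu\otimes1)\Delta(x)=\mu(x)\cdot1 .
\end{equation}
We evaluate a circle by cutting it open and applying $\mu$. By (\ref{kill}) the position of the cut does not matter, and the result is $\W\circ\iota_n$.

Identify $\g^*$ with $S^1\g$ by the metric. Then $c$ becomes an element $\bc$ of $\Lie G$ with coefficients in the commutative algebra $(R\otimes S\g)_{\rm even}$. Write $\bc_A$ for its matrix on a $G$-module $A$. Since $\g$ is odd, $\W(\omega_{2j})=-\tr\bc_V^{2j}$. Therefore
\[
\W(\Upsilon^2)=\Td(\bc),\qquad\text{where }\Td(X)=\det\nolimits_V\frac{X/2}{\sinh(X/2)}.
\]

\sub{2.4}{The Kontsevich integral.}
We use the following properties.
\begin{itemize}
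\item[(Z1)] $Z$ commutes with doubling, reversing and deleting a component \cite{LM}.
\item[(Z2)] Suppose $T'$ is obtained from $T$ by sliding a component $J$ over a closed component $K$. Compute $\cZ(T)$ with $K$ cut open at the foot of the band. Then $\cZ(T')$ is obtained by doubling this interval, inserting one copy into $J$, and closing the other (\cite[Proposition 1.3]{LMO}, \cite[\S2]{MO}).
\item[(Z3)] For a vertical strand encircled by a $0$-framed unknot, with the legs on the unknot symmetrized, $Z$ is the disjoint union of $\Upsilon$ on the unknot with the exponential of the chord joining the two components (\cite{BLT}, \cite[Theorem 4]{BL}).
\item[(Z4)] Modulo diagrams with a trivalent vertex, $\sym^{-1}Z(T)=\exp(\frac12\sum\ell_{ij}t_{ij})$ for a presentation $T$ with its circles cut open. Here $\ell_{ij}$ is the linking matrix of all components and $t_{ij}$ is the chord from $i$ to $j$.
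\end{itemize}
The proof of (Z2) is local, so $J$ may be an arc. With an even associator it runs as follows. The q-tangle from $(a(bc))$ to $c$ that caps $a$ with $b$ contributes $\Delta(\nu^{1/2})$ on $b,c$ and $\nu^{-1/2}$ on $c$ \cite[proof of Theorem 2.7]{CL}. The band is this tangle followed by its mirror image. It therefore contributes $\Delta(\nu)$ on the doubled $K$ and $\nu^{-1}$ on the surviving copy, which is (Z2).

\medskip
Let $R$ be a Poincar\'e algebra. Colour the vertical strand in (Z3) by an object $A$, and let $K_A\in\End(A)$ be the result of applying $\W\iota_n\cZ$.

\begin{stm}{2.5 Lemma.}
$K_A=\mu\big(\Td(\bc)\exp\bc_A\big)$. In particular $K_A$ is homogeneous of $R$-degree $2n$.
\end{stm}

\begin{pf}
By (Z3), $K_A$ is $\mu$ of the product in $U$ of $\Td^{1/2}(\bc)\exp\bc_A$ and $\Td^{1/2}(\bc)$, the second factor coming from the extra $\nu$. In every term of either factor the $R$-degree equals the $U$-degree. Their product in $U$ is their product in $S\g$, plus terms whose $R$-degree exceeds their $U$-degree. These last terms contribute nothing, because $\mu$ selects $U$-degree $2n$ and $R^{>2n}=0$.
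\end{pf}

\medskip
We say that $R$ is a {\it Riemann--Roch algebra} if it is a Poincar\'e algebra and
\begin{itemize}
\item[(R3)] $\sdim\Hom(\one,A)=\zeta^{-1}\int\tr K_A$ for every irreducible even $G$-module $A$.
\end{itemize}
The {\it form of $R$} is the linear form $\varphi=\zeta^{-1}\int\circ\,\W$ on $\A_n(\emptyset)$. When $G=\Sp(V)$, we have $p_{2j}(\bc)=-\frac12\W(\omega_{2j})$ and $\mu\circ\W=\W\circ\cl$ on diagrams with $2n$ legs. So by Lemma 2.5 the right side of (R3) is $\chi_\varphi(A)$.

For an object $A$, choose a basis $e_i$ of $\Hom(\one,A)$ that is homogeneous for degree and parity. Let $e^i\in\Hom(A,\one)$ be the dual basis, so that $\int e^i\circ e_j=\delta_{ij}$. The next identity is what allows a connected manifold to be glued to itself.

\begin{stm}{2.6 Proposition.}
If $R$ is a Riemann--Roch algebra, then $\zeta^{-1}K_A=\sum_ie_i\circ e^i$ for every object $A$.
\end{stm}

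\begin{pf}
Call the right side $\Pi_A$. It has $R$-degree $2n$, because the degrees of $e_i$ and $e^i$ add up to $2n$.

Both sides commute with $G$-linear maps $h:A\to A'$ of either parity. For $K$ this follows from Lemma 2.5. For $\Pi$, let $e'_j$ be the basis for $A'$. The tensors $\sum he_i\otimes e^i$ and $\sum e'_j\otimes e'^jh$ are equal, since both represent the map $x\mapsto hx$ from $\Hom(\one,A)$ to $\Hom(\one,A')$. Composing the two factors gives $h\Pi_A=\Pi_{A'}h$.

We may therefore assume that $A$ is irreducible and even. By Schur's lemma the part of $\End(A)$ of degree $2n$ is $R^{2n}\cdot1_A$, so it suffices to compare traces. We have
\[
\int\tr\Pi_A=\sum_i(-1)^{|e_i|}\int e^i\circ e_i=\sdim\Hom(\one,A),
\]
and (R3) finishes the proof.
\end{pf}

\sub{2.7}{The universal coefficient algebra.}
Let $G=\Sp(V)$. Let $\Lambda$ be the exterior algebra generated, in degree one, by the coefficients of a generic symmetric cubic form $c$ on $V$. Let $B_n$ be its quotient by the ideal generated by the elements $\partial_ar$, where $r$ is a generator. This ideal is $G$-stable, and by the Leibniz rule it contains $\partial_a\Lambda$. So $B_n$ is a coefficient algebra. The relations say that $c$ commutes with $\alpha$; they are the coefficients of the IHX tensor. The following statement is in the spirit of \cite{Ko}, and its pigeonhole step is that of \cite[Lemma 3.3]{LMO}.

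\begin{stm}{Proposition.}
For $k\le n$, the map $\W:\A_k(\emptyset)\to(B_n^{2k})^G$ is an isomorphism. There are no invariants in odd degrees.
\end{stm}

\begin{pf}
The second statement holds because $-1\in G$. For the first we use the two fundamental theorems of invariant theory for $\Sp(V)$ \cite{We}. The space $(\g^{\otimes6k})^G$ is spanned by the perfect matchings of $6k$ points. The relations are spanned by the sums over all matchings of $2n+2$ chosen points, the other points being matched in a fixed way. No signs occur in these sums, since $\g$ is odd.

Group the points into $2k$ triples and pass to $\Lambda^{2k}$. Matchings become trivalent graphs modulo AS. As $2n+2>2k$, two of the chosen points of any relation lie at the same vertex. The relation is symmetric in these two points, so it vanishes by AS. Hence $(\Lambda^{2k})^G$ is the space of graphs modulo AS.

Since $G$ is reductive, the invariants of the ideal in degree $2k$ are the image of $(\Lambda^{2k-2}\otimes\g^{\otimes4})^G$ under multiplication by the IHX tensor. By the first fundamental theorem this image is the span of the IHX relations.
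\end{pf}

\begin{stm}{2.8 Proposition.}
Let $G=\Sp(V)$, let $B$ be a coefficient algebra that is finite-dimensional in each degree, and let $\int$ be a nonzero even invariant linear form on $B^{2n}$. Suppose $\varphi=\zeta^{-1}\int\circ\,\W$ is integral. Then there are a Riemann--Roch algebra $R$ and a graded $G$-equivariant homomorphism $B\to R$ preserving $c$ and $\int$. Its kernel is the radical of the pairing $\int rr'$ on $B$.
\end{stm}

\begin{pf}
The quotient $\bar B$ of $B$ by this radical is a finite-dimensional Poincar\'e algebra. Let $t\in\bar B^{2n}$ satisfy $\int t=1$.

Every irreducible $G$-module $A$ has an invariant non-degenerate form, which is symmetric or skew. Choose a super vector space $E_A$ with
\[
\sdim E_A=\chi_\varphi(A)-\sdim(\bar B\otimes A)^G ,
\]
and with an even non-degenerate form that is supersymmetric in the first case and super-skew in the second. This is possible for any integer value of the right side, since the form forces only one of the two parity components to have even dimension. Then $E=\bigoplus_AA\otimes E_A$ carries an even, invariant, non-degenerate, supersymmetric form $(\ ,\ )$.

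Put $R=\bar B\oplus E$, with $E$ in degree $n$, and define
\[
\bar B^{>0}\cdot E=0,\qquad e\cdot e'=(e,e')\,t\quad(e,e'\in E).
\]
This product is supercommutative. It is associative because any product of three elements of positive degree, one of them in $E$, is zero for either bracketing. Condition (R2) holds on $E$ because the coefficients of $c$ annihilate $E$. So $R$ is a Poincar\'e algebra with form $\varphi$. Finally $\sdim(R\otimes A)^G=\chi_\varphi(A)$ by construction, which is (R3).
\end{pf}

\section{The TQFT}

Fix a Riemann--Roch algebra $R$. Define invertible even elements of $R^G=\End(\one)$ by
\[
D=\zeta\,\W(\gamma),\qquad\delta=\zeta\,\W(e^{-\theta/16}).
\]
By (L1), $\W(u_\pm)=D\delta^{\pm1}$. The state space of $\Sigma_g$ will be
\[
\T_g=\Hom(U^{\otimes g},\one)=\big(R\otimes(\Lambda^\bullet V^*)^{\otimes g}\big)^G .
\]

\sub{3.1}{The invariant $\tau$.}
Let $T$ be a presentation of $M$. Parenthesize its endpoints so that each group is a block, with an inner parenthesization depending only on the genus. By 2.3 we obtain an even morphism
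\[
F(T)=\W\iota_n\cZ(T)\in\Hom(\one,U^{\otimes g_1}\otimes\dots\otimes U^{\otimes g_k}).
\]
Only finitely many terms of $\cZ(T)$ contribute, since $R$-degree and $U$-degree are bounded. For $f_i\in\T_{g_i}$ put
\begin{equation}\label{tau}
\tau(M,s)(f_1\otimes\dots\otimes f_k)=\int\delta^{\,s-\sigma(L)}D^{-|L|}\,(f_1\otimes\dots\otimes f_k)\circ F(T).
\end{equation}
For a disconnected manifold, take the tensor product of the forms of its components.

\begin{stm}{Proposition.}
The form $\tau(M,s)$ does not depend on the presentation or on the outer parenthesization. Reordering the boundary components permutes its arguments with the Koszul sign.
\end{stm}

\begin{pf}
Consider a q-tangle placed just below the coupons, in which each bundle is the cable of a single strand. By (Z1), every leg on such a strand is attached to the whole bundle. If the $i$-th bundle carries any legs, the uppermost one acts by $\alpha$ immediately before $f_i$, and the term vanishes by (\ref{kill}). So only the terms without legs on the bundles survive. By (Z1) again, these give the integral of the tangle with the bundles deleted.

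Hence changes of outer parenthesization and moves (b), (c) have no effect, and move (a) acts as the symmetry of $\Sc$. This settles (M1). Under (M2) the $2n$ symmetrized legs on the reversed component contribute $(-1)^{2n}=1$. Invariance under (M3) follows from $\W(u_\pm)=D\delta^{\pm1}$. Invariance under (M4) follows from (Z2) and (\ref{integral}).
\end{pf}

\begin{stm}{3.2 Proposition (gluing formula).}
For each $g$ there is an even element $\kappa_g\in\T_g\otimes\T_g$ with the following property. If $(M',s')$ is obtained from a weighted bordered manifold $(M,s)$ by gluing two boundary components of genus $g$, then $\tau(M',s')$ is obtained from $\tau(M,s)$ by inserting $\kappa_g$ in the two corresponding arguments.
\end{stm}

\begin{pf}
Let $A=U^{\otimes g}$. Define an even morphism $b:A\otimes A\to\one$ as follows. Compose two groups of arcs with $Z$ of the $2g$ nested caps, add $\nu$ to each of the $g$ resulting circles, evaluate the circles by $\mu$, and multiply by $D^{-g}$. With $e_i,e^i$ as in 2.6, set
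\[
b_i=b\circ(e_i\otimes1)\in\T_g,\qquad\kappa_g=\sum_i(-1)^{|e_i|}\,e^i\otimes b_i .
\]
Fix homogeneous arguments for the boundary components that are not glued. As in 3.1, once these are applied, their bundles can be ignored in any change of parenthesization.

Suppose first that the two surfaces lie in different components, presented as in Proposition 1.3(1). Multiply $F(T_1)$ and $F(T_2)$ by their normalizing factors from (\ref{tau}) and apply the fixed arguments. This gives $x,y\in\Hom(\one,A)$. Since $|L'|=|L_1|+|L_2|+g$ and $x=\sum_i e_i\int e^i\circ x$, Proposition 1.3 gives
\[
\tau(M',s')=\int b\circ(x\otimes y)=\sum_i\Big(\int e^i\circ x\Big)\Big(\int b_i\circ y\Big).
\]
This is the result of inserting $\kappa_g$. Indeed, a nonzero term has $|x|=|e_i|=|b_i|$, so the sign in $\kappa_g$ cancels the Koszul sign from moving $b_i$ past $x$.

Now suppose that they lie in the same component, presented as in Proposition 1.3(2). The normalized $F(T)$ with the fixed arguments applied is an element $X\in\Hom(\one,A\otimes A)$. We have $|L'|=|L|+g+1$. By (Z1) and 2.3, the encircling unknot acts on the first factor $A$ by $K_A$. Since $K_A$ has top degree, $D^{-1}K_A=\zeta^{-1}K_A$. Proposition 2.6 now gives
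\[
\tau(M',s')=\int b\circ(\zeta^{-1}K_A\otimes1)\circ X=\sum_i\int b_i\circ(e^i\otimes1)\circ X=\sum_i(-1)^{|e_i|}\int(e^i\otimes b_i)\circ X .
\]
This is again the result of inserting $\kappa_g$.
\end{pf}

\begin{stm}{3.3 Proposition (non-degeneracy).}
The form $\beta_g=\tau(C_g,0)$ on $\T_g$ is supersymmetric and non-degenerate, and $\kappa_g$ is its inverse.
\end{stm}

\begin{pf}
The cylinder has a diffeomorphism exchanging its two parametrized ends, so $\beta_g$ is supersymmetric. Regard the copies of $S\g$ belonging to the components of $T_g$ as functions of odd vector variables $a_j,a'_j,z_j$. By (Z4) and 1.4, the part of $F(T_g)$ of $R$-degree zero is
\begin{equation}\label{delta}
\mu_{z_1}\cdots\mu_{z_g}\exp\sum_j\langle z_j,a_j\pm a_j'\rangle=\text{const}\cdot\prod_{j=1}^g\prod_{m=1}^{2n}(a_{j,m}\pm a'_{j,m}),
\end{equation}
with a nonzero constant. The expansion of the product pairs each monomial in the $a_{j,m}$ with the complementary monomial in the $a'_{j,m}$. So it is a non-degenerate element of $A\otimes A$, where $A=U^{\otimes g}$.

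Since $R^{>0}$ is nilpotent, $F(T_g)$ defines an isomorphism $A^*\to A$ in $\Sc$. Hence $f\mapsto(f\otimes1)\circ F(T_g)$ is a bijection $\Hom(A,\one)\to\Hom(\one,A)$. The pairing given by $\int$ is perfect and $D$ is invertible, so $\beta_g$ is non-degenerate. Two cylinders glue to a cylinder, so $\beta_g\kappa_g\beta_g=\beta_g$ by Proposition 3.2. Thus $\kappa_g=\beta_g^{-1}$.
\end{pf}

\begin{stm}{3.4 Theorem.}
Every Riemann--Roch algebra $R$ defines a TQFT with state spaces $\T_g$. Its value on closed connected manifolds is $I_\varphi$, where $\varphi$ is the form of $R$. Raising the weight of a component by one acts as multiplication by $\delta$.
\end{stm}

\begin{pf}
Assign $\T_{g_1}\otimes\dots\otimes\T_{g_k}$ to the object $(g_1,\dots,g_k)$. For a morphism, use $\kappa_g=\beta_g^{-1}$ to turn the arguments of $\tau$ belonging to the top into outputs. Cylinders go to identities by Proposition 3.3. Composition is respected by Proposition 3.2, applied to one surface at a time. The functor is symmetric monoidal by 3.1.

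For closed $M=S^3_L$ we have $|L|=\sigma_++\sigma_-+b_1(M)$, so (\ref{tau}) becomes
\[
\tau(M,s)=\int\delta^sD^{-b_1(M)}\,\W(\Omega_n(M)).
\]
By (L2) we may replace $D^{-b_1(M)}$ by $\zeta^{-b_1(M)}$. Since $\int\circ\,\W=\zeta\varphi$, this is (\ref{Iphi}).
\end{pf}

\medskip
In particular the signature extension of the whole mapping class group acts on $\T_g$, with its central generator acting by $\delta$.

If $\varphi\neq0$ is integral, Proposition 2.7 provides an invariant form $\int$ on $B_n^{2n}$ with $\int\circ\,\W=\zeta\varphi$. Proposition 2.8 then gives a Riemann--Roch algebra with form $\varphi$, which we denote by $R_\varphi$. This proves the existence statement in part 1 of Theorem 0.4.

\sub{3.5}{A trace formula.}
For $h$ as in 1.4, let $M_h$ be the closed weighted manifold obtained by gluing the two ends of $C_h$. Any TQFT assigns to $M_h$ the supertrace of the operator of $C_h$. Write $S_\lambda$ for a Schur functor and $\lambda'$ for the transposed partition.

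\begin{stm}{Lemma.}
For every linear form $\varphi$ on $\A_n(\emptyset)$,
\begin{equation}\label{trace}
I_\varphi(M_h)=\sum_\lambda(-1)^{|\lambda|}\,\chi_\varphi(S_{\lambda'}V)\,\tr(h_*\,|\,S_\lambda\cc^g),
\end{equation}
where $\lambda$ runs over the partitions with at most $g$ rows and $\lambda_1\le2n$.
\end{stm}

\begin{pf}
Both sides are linear in $\varphi$, and the integral forms span the dual of $\A_n(\emptyset)$. So we may assume that $\varphi$ is integral and nonzero, and use the TQFT of $R_\varphi$.

Let $A=U^{\otimes g}$. By the proof of 3.3 there is a unique $\Theta\in\End(A)$ with $F(T_h)=(\Theta\otimes1)\circ F(T_g)$. The two presentations have the same link $L$, so $C_h$ acts on $\T_g$ by $f\mapsto f\circ\Theta$.

By (Z4) and 1.4, the part of $F(T_h)$ of $R$-degree zero is obtained from (\ref{delta}) by substituting $h_*a$ for $a$ and multiplying by the exponential of a quadratic form in $a$. Multiplication by that exponential is the identity plus terms raising the $U$-degree. Filter $\T_g$ first by $R$-degree and then by $U$-degree. On the associated graded space the operator is induced by the substitution alone.

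Cauchy's formula gives $A=\Lambda^\bullet(V\otimes\cc^g)=\bigoplus_\lambda S_{\lambda'}V\otimes S_\lambda\cc^g$, where the summand of $\lambda$ has parity $|\lambda|$. Representations of $\Sp(V)$ are self-dual, so (R3) gives (\ref{trace}).
\end{pf}

\medskip\noindent{\it Remark.}
For $g=2$ and $h=1$ the right side of (\ref{trace}) is $\langle\Td\cdot\prod_iy_i^2\rangle_\varphi=0$. A TQFT with partition function $I_\varphi$ and no odd vectors would thus assign the zero space to $\Sigma_2$. Every nonempty closed 3-manifold contains $\Sigma_2$, so $I_\varphi$ would vanish, and $\varphi=0$ by (L3).

\sub{3.6}{Necessity of integrality.}

\begin{pf}[End of the proof of Theorem 0.4, part 1.]
Suppose that some TQFT has partition function $I_\varphi$. Consider the group of isotopy classes of $h$ with $\det h_*=1$. By 1.4 the function $h\mapsto I_\varphi(M_h)$ is a supertrace of a representation of this group. So it is an integer combination of irreducible characters.

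The group maps onto $SL_g(\zz)$, which is Zariski dense in $SL_g(\cc)$. Hence the representations $S_\lambda\cc^g$ are irreducible, and two of them are isomorphic only if the partitions differ by a multiple of $(1^g)$. If $\lambda_1=2n$ and $\lambda_g=0$, no other partition in (\ref{trace}) differs from $\lambda$ in this way. Irreducible characters of a group are linearly independent, so $\chi_\varphi(S_{\lambda'}V)\in\zz$ for such $\lambda$.

Let $\pi$ be any partition with at most $2n$ rows. Take $g>\pi_1+1$ and $\lambda'=\pi+(1^{2n})$. Then $\lambda_1=2n$, $\lambda_g=0$, and $S_{\lambda'}V\cong S_\pi V$ as $\Sp(V)$-modules. The modules $S_\pi V$ span the representation ring of $\Sp(V)$ over $\zz$. Thus $\varphi$ is integral.
\end{pf}

\sub{3.7}{The anomaly.}

\begin{pf}[Proof of Theorem 0.4, part 2.]
Suppose the three conditions hold. By Proposition 2.7, $\W(\theta)$ pairs to zero with every invariant element of $B_n$, and hence with all of $B_n$. So it vanishes in $R_\varphi$. As $\zeta=1$, we get $\delta=1$. The TQFT of $R_\varphi$ is therefore anomaly-free, and its partition function is $\varphi\circ\Omega_n$.

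Conversely, suppose an anomaly-free TQFT has partition function $\varphi\circ\Omega_n$. Fix an integral homology sphere $Y$ and let
\[
m(p)=\varphi\big(\Omega_n(Y\#S^3_{O^p})\big),\qquad p\in\zz .
\]
These manifolds are obtained from two fixed pieces by gluing along a torus with the $p$-th power of a Dehn twist. So $m(p)$ is a matrix coefficient of the $p$-th power of an invertible operator on a finite-dimensional space. For $p\ge1$ it agrees with
\[
P(p)=\varphi\big(\Omega_n(Y)\,u_+^{-1}\,\iota_n\cZ(O^p)\big),
\]
which is a polynomial in $p$, because the framing enters $Z$ through the exponential of $p/2$ times a chord.

The difference $m-P$ satisfies a linear recurrence with nonzero first and last coefficients, and it vanishes for $p\ge1$. So it vanishes for all $p$. At $p=-1$ this says $\varphi(\Omega_n(Y))=\varphi(\Omega_n(Y)\,u_-/u_+)$. By (L1) and (L3), $\varphi$ vanishes on the ideal generated by
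\[
(-1)^ne^{\theta/8}-1 .
\]
For odd $n$ this element is a unit, contradicting $\varphi\neq0$. For even $n$ it is $\theta$ times a unit. So $n$ is even and $\varphi$ vanishes on the multiples of $\theta$. Then $I_\varphi(M,s)=\varphi(\Omega_n(M))$ for all $s$, and $\varphi$ is integral by part 1.
\end{pf}

\sub{3.8}{Comparison with the diagram-valued theories.}
Fix genera $g_1,\dots,g_k$, with $k\ge1$. Let $\mathcal B$ be the space of open chord diagrams whose legs are labelled by the arcs of a presentation. We impose AS, IHX, and for each group the relation that the sum of all ways of attaching the end of an edge to the legs of that group is zero. This is the space of diagrams on a union of chain graphs used in \cite{MO,CL}, with its legs symmetrized. Up to normalization, the invariants of those papers are assembled from the elements
\[
z_n(T)=(\zeta\gamma)^{-|L|}\sym^{-1}\iota_n\cZ(T)\in\mathcal B .
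\]
Let $\mathcal B_{v,l}$ be the part of $\mathcal B$ with $v$ trivalent vertices and $l$ legs.

\begin{stm}{Proposition.}
Let $2n\ge3v+l+k$, and let $\psi$ be a nonzero linear form on $\mathcal B_{v,l}$. There are a Riemann--Roch algebra and vectors $f_i\in\T_{g_i}$ such that, whenever $T$ is a presentation of $M$ of genera $g_1,\dots,g_k$,
\[
\tau(M,\sigma(L))(f_1\otimes\dots\otimes f_k)=\psi(z_n(T)).
\]
\end{stm}

\begin{pf}
Repeat the construction of 2.7 with more generators, namely the coefficients of generic even maps $f_i:U^{\otimes g_i}\to\one$. Give those of $f_1$ degree $2n-v-k+1$, and all other generators degree one. Dividing by the elements $\partial_ar$, for all generators $r$, gives a coefficient algebra $B$.

The ideal is homogeneous in $c$, in each $f_i$, and in the total number of legs. Consider the part of $B^G$ of degree $v$ in $c$, linear in each $f_i$, and with $l$ legs. It lies in $B^{2n}$. The proof of 2.7 identifies it with $\mathcal B_{v,l}$, by the map $x\mapsto(f_1\otimes\dots\otimes f_k)\circ\W(x)$. Here the second fundamental theorem gives no relations, because only $3v+l<2n+2$ points are matched. The new generators of the ideal give the relations attached to the groups.

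Let $\int$ be the invariant form that equals $\psi$ on this part and vanishes on the other multihomogeneous parts. Then $\int\circ\,\W=0$ on $\A_n(\emptyset)$, and the zero form is integral. Apply Proposition 2.8 and formula (\ref{tau}).
\end{pf}

\section{The Casson--Walker--Lescop and Rozansky--Witten TQFTs}

\sub{4.1}{Degree one.}
Let $\lambda$ be the Casson--Walker--Lescop invariant. Let $|H_1(M)|$ be the order of $H_1(M;\zz)$, taken to be $0$ if this group is infinite. By \cite{LMO,HB},
\[
\Omega_1(M)=|H_1(M)|+(-1)^{b_1(M)}\tfrac12\lambda(M)\,\theta .
\]
Kerler \cite{Ke} expressed $\lambda$ through weights in the Frohman--Nicas theory, and the $N=1$ truncation in \cite{CL} gives a functor on Lagrangian cobordisms. On all cobordisms we have the following.

\begin{stm}{Corollary.}
Let $a\in\cc$ and $i=\sqrt{-1}$. The function
\[
(M,s)\longmapsto a\,i^{\,s+1+b_1(M)}\Big(\lambda(M)-\frac s8\,|H_1(M)|\Big)
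\]
on closed connected weighted manifolds is the partition function of a TQFT if and only if $a\in12\zz$. For $a\neq0$, no anomaly-free TQFT has partition function $a(-1)^{b_1}\lambda$.
\end{stm}

\begin{pf}
The function is $I_\varphi$ for $\varphi(\theta)=2a$. We have $\langle p_2\rangle_\varphi=-a$ and $\Td=1-p_2/12+\cdots$. So $\chi_\varphi(1)=a/12$ and $\chi_\varphi(y_1)=-a$, and $\varphi$ is integral exactly when $a\in12\zz$. Apply Theorem 0.4; for $a=0$ take the zero theory.
\end{pf}

\sub{4.2}{Degree two.}
Let $\theta_2$ be the graph obtained by joining two copies of $\omega_2$ along both legs. Then $\theta^2,\theta_2$ is a basis of $\A_2(\emptyset)$, and $\cl(\omega_2^2)=\theta^2+2\theta_2$, $\cl(\omega_4)=\frac52\theta_2$. Take $\varphi(\theta^2)=0$ and $\varphi(\theta_2)=t$. Then $\langle p_2^2\rangle_\varphi=t/2$ and $\langle p_4\rangle_\varphi=-5t/4$, while
\[
\Td=1-\frac{p_2}{12}+\frac{p_2^2}{288}+\frac{p_4}{1440}+\cdots .
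\]
The values of $\chi_\varphi$ on $1$, $y_1+y_2$, $(y_1+y_2)^2$ and $y_1y_2$ are $t/1152$, $-7t/48$, $t/2$ and $7t/8$. So $t$ times the coefficient of $\theta_2$ in $\Omega_2$ is the partition function of an anomaly-free TQFT if and only if $t\in1152\,\zz$. In these theories the whole mapping class group of every closed surface acts linearly.

\begin{stm}{4.3 Theorem.}
Let $X$ be a compact connected hyperk\"ahler manifold of complex dimension $2n$, with holomorphic tangent bundle $T_X$. There is a TQFT with state spaces
\[
\T_g=\bigoplus_qH^q\big(X,(\Lambda^\bullet T_X)^{\otimes g}\big)
\]
and partition function $I_{\varphi_X}$. Here $\varphi_X$ is the Rozansky--Witten weight system of $X$, normalized as in the proof so that $\chi_{\varphi_X}$ is the holomorphic Euler characteristic.
\end{stm}

\begin{pf}
Let $V$ be a fibre of $T_X$, and let $G\subset\Sp(V)$ be the complexification of the closure of the holonomy group. Each $G$-module $A$ gives a holomorphic vector bundle $A_X$ with a connection $\nabla$ whose curvature has type $(1,1)$. The algebra $\cc[G]$ is a direct sum of finite-dimensional modules under two commuting actions of $G$. Use one action to form the associated bundle, and put
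\[
R^q=H^q(X,\cc[G]_X),
\]
with parity $q$ and the cup product. The other action makes $R$ a $G$-algebra, and $(R\otimes A)^G=H^\bullet(X,A_X)$ compatibly with products. Let $c\in H^1(X,T_X^*\otimes(\Lie G)_X)$ be the class of the curvature, that is, the Atiyah class.

Condition (R1) is the Bianchi identity \cite{RW,Ka}. If $\eta$ is a $\bar\partial$-closed $(0,q)$-form with values in $A_X$, then $\bar\partial(\nabla^{1,0}\eta)$ is, up to sign, the curvature applied to $\eta$. So $c$ applied to the class of $\eta$ is zero, which is (R2).

The metric is Ricci-flat, so holomorphic tensor fields are parallel by Bochner's principle \cite{Be}. Every irreducible $G$-module is a summand of a tensor power of $V$. Hence $H^0(X,A_X)=A^G$, which means $R^0=\cc$. The canonical bundle is trivial, so Serre duality shows that $R^{2n}$ is a trivial $G$-module of dimension one and that the pairing into it is non-degenerate. Thus $R$ is a Poincar\'e algebra for any choice of $\int:R^{2n}\cong\cc$.

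Let $p$ be an invariant polynomial of degree $2n$ on $\Lie G$. Then $p(\bc)$ lies in $H^{2n}(X,\Lambda^{2n}T_X)\cong H^{2n,2n}(X)$. By Chern--Weil theory it is the characteristic class $p(X)$ times a nonzero constant that does not depend on $p$. So we can normalize $\int$ to make $\zeta^{-1}\int\mu(p(\bc))=\int_Xp(X)$ for all such $p$. The Chern roots of $T_X$ come in opposite pairs, so $\Td$ corresponds to the Todd class of $X$. By Lemma 2.5, condition (R3) now reads
\[
\sum_q(-1)^q\dim H^q(X,A_X)=\int_X\Td(X)\ch(A_X),
\]
which is the Hirzebruch--Riemann--Roch theorem.

Theorem 3.4 applies, and $T_X^*\cong T_X$ gives the stated spaces. For a closed graph $\Gamma$ of degree $n$, the class $\W(\Gamma)\in H^{2n}(X,\mathcal O_X)$ is the contraction of Atiyah classes that defines its Rozansky--Witten weight \cite{Ka,RoW}. So the form of $R$ is $\varphi_X$.
\end{pf}

\medskip
For a K3 surface $\chi(\mathcal O_X)=2$, so Theorem 4.3 realizes the value $a=24$ in Corollary 4.1. The smallest positive value, $a=12$, is realized by the algebra of Proposition 2.8.

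\end{document}
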